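\documentclass[11pt]{article}
\usepackage[margin=0.75in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\tOm}{\widetilde{\Omega}}
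\newcommand{\Prob}[1]{\mathbb{P}\left[#1\right]}

\title{The Threshold for $(n,q,2)$-Steiner Systems\\ up to a Polylogarithmic Factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $q\ge 3$ there is a constant $a$ such that, for $p\ge n^{-(q-2)}\log^a n$ and admissible $n$, the random hypergraph $\cG^{(q)}(n,p)$ asymptotically almost surely contains an $(n,q,2)$-Steiner system. The exponent $q-2$ is best possible and improves the exponent $(q-6)/2$ of Delcourt, Kelly, and Postle.
\end{abstract}

\section{Introduction}

An \textit{$(n,q,r)$-Steiner system} is a family of $q$-element subsets of an $n$-element set that covers each $r$-element subset exactly once. Counting the members through a fixed $i$-set shows that one can exist only if $\binom{q-i}{r-i}$ divides $\binom{n-i}{r-i}$ for all $0\le i<r$. We call such $n$ \textit{admissible}.

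Kirkman~\cite{K47} showed that admissibility suffices when $(q,r)=(3,2)$, and Wilson~\cite{Wi} showed that it suffices when $r=2$ and $n$ is large. For general $q$ and $r$ and large $n$ this is a theorem of Keevash~\cite{K14}. Other proofs were given by Glock, K\"uhn, Lo, and Osthus~\cite{GKLO}, using iterative absorption, and by Delcourt and Postle~\cite{DPI}, using refined absorption. Our subject is whether a Steiner system can still be found when only a sparse random collection of $q$-sets may be used.

\begin{definition}
The random hypergraph $\cG^{(q)}(n,p)$ is formed by keeping each $q$-subset of $[n]$ with probability $p$, independently. A function $p^*(n)$ is a \textit{threshold} for $(n,q,r)$-Steiner systems if, along admissible $n$, the probability that $\cG^{(q)}(n,p)$ contains one tends to $0$ when $p/p^*\to0$ and to $1$ when $p/p^*\to\infty$.
\end{definition}

The case $r=1$ is Shamir's problem on perfect matchings, for which Johansson, Kahn, and Vu~\cite{JKV} found the threshold $n^{-(q-1)}\log n$. For $r=q-1$, Simkin~\cite{S17} gave an upper bound $n^{-\eps}$ with $\eps=\eps(q)>0$. Later progress has relied on the theorems of Frankston, Kahn, Narayanan, and Park~\cite{FKNP} and of Park and Pham~\cite{PP} on expectation thresholds. For triple systems, Sah, Sawhney, and Simkin~\cite{SSS} obtained $n^{-1+o(1)}$, and Kang, Kelly, K\"uhn, Methuku, and Osthus~\cite{KKKMO} obtained $n^{-1}\log^2n$. The correct order $n^{-1}\log n$ is due to Jain and Pham~\cite{JP} and, independently, Keevash~\cite{K22}.

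In general, some $r$-set typically lies in no edge at all when $p=o(n^{-(q-r)}\log n)$. This is believed to be the only obstruction.

\begin{conj}[Kang, Kelly, K\"uhn, Methuku, and Osthus~\cite{KKKMO}]\label{conj}
For all $q>r\ge1$, the function $n^{-(q-r)}\log n$ is a threshold for $(n,q,r)$-Steiner systems.
\end{conj}

For $r=2$, Delcourt, Kelly, and Postle~\cite{DKP} proved that the threshold is at most $n^{-(q-6)/2-\beta}$ for a small $\beta=\beta(q)>0$; see also the survey~\cite{Po}. To our knowledge this has remained the best bound for $q\ge4$. It gives nothing for $q\in\{4,5\}$, and for large $q$ its exponent is about half the conjectured one. It is explained in~\cite{DKP} why the method used there cannot take the exponent past $q/2$. We prove the case $r=2$ of Conjecture~\ref{conj} up to the power of the logarithm.

\begin{thm}\label{thm:main}
For every integer $q\ge3$ there exists $a>0$ such that, if $n$ is admissible and $p\ge n^{-(q-2)}\log^an$, then $\cG^{(q)}(n,p)$ contains an $(n,q,2)$-Steiner system with probability $1-o(1)$.
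\end{thm}

In particular, the threshold is $n^{-(q-2)+o(1)}$ for every $q\ge 3$.

It is convenient to work with graphs. By a \textit{clique} we always mean a copy of $K_q$. A \textit{packing} is a set of pairwise edge-disjoint cliques, and a \textit{decomposition} of a graph $G$ is a packing whose union is $G$. Thus $(n,q,2)$-Steiner systems are the decompositions of $K_n$. A graph is \textit{divisible} if its degrees are multiples of $q-1$ and its number of edges is a multiple of $\binom q2$.

\begin{definition}
A random set $\cF$ is \textit{$\sigma$-spread} if $\Prob{\cS\subseteq\cF}\le\sigma^{|\cS|}$ for every set $\cS$. When $\cF$ is a family of cliques, we require this only for packings $\cS$.
\end{definition}

For a random decomposition the restriction to packings makes no difference. By~\cite{FKNP}, or by Lemma~\ref{lem:fragment} below, Theorem~\ref{thm:main} is a consequence of the next result.

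\begin{thm}\label{thm:spread}
For every integer $q\ge3$ there exists $a>0$ such that, if $n$ is sufficiently large and $K_n$ is divisible, then $K_n$ has an $(n^{-(q-2)}\log^an)$-spread random decomposition.
\end{thm}

Two parts of Conjecture~\ref{conj} are not reached by our argument. The first is the exact power of the logarithm when $r=2$ and $q\ge4$. Our constant $a$ is large, and the proof loses logarithmic factors in several places. The second is the case $r\ge3$, where it would already be interesting to prove the upper bound $n^{-(q-r)+o(1)}$.

\section{Proof Overview}\label{s:overview}

\subsection{Absorption and Bounded Boosters}

The outer structure of the proof is that of~\cite{DPI,DKP}. We reserve a sparse random graph $X$ and build an \textit{omni-absorber} for it: a graph $A$ such that $L\cup A$ has a decomposition for every divisible $L\subseteq X$. A nibble covers all edges outside $X\cup A$, with the help of some edges of $X$, and $A$ absorbs the rest. The nibble is easily made spread. The difficulty lies in the cliques used to decompose $L\cup A$.

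In~\cite{DKP}, each of these cliques is replaced by a randomly embedded \textit{booster}, a fixed graph with two disjoint decompositions. Boosting spread in this way goes back to~\cite{SSS}, and Lesgourgues and Postle~\cite{LP} recently used it to get nearly optimal spread for Latin squares of high girth. However, as observed in~\cite{DKP}, each vertex of a booster lies in at least two cliques of each decomposition. Its embedding therefore supplies at most $q/2$ random vertices per clique, while we need $q-2$.

\subsection{Large Random Boosters}

We use boosters with nearly linearly many vertices, whose isomorphism type is itself random. Take two random $(q-1)$-uniform perfect matchings of a set of $n/\mathrm{polylog}\,n$ vertices, and two further vertices $v,v'$. We may join $v$ to the first matching and $v'$ to the second, or the reverse. The two packings cover the same graph, and each has spread $n^{-(q-2)}\,\mathrm{polylog}\,n$. Our version of this construction is a random lift of the grid booster of~\cite{DKP}.

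Such a booster operates a \textit{switch}, which exchanges one vertex of a clique for another. As in the layered construction of~\cite{DKP}, $q$ successive switches move a clique to a new, random position. But these boosters are so large that $K_n$ has room for only $n\,\mathrm{polylog}\,n$ of them, and we need $n^2/\mathrm{polylog}\,n$ switches.

\subsection{Sharing a Booster}

The main step is to operate all these switches with shared structures. Regard a clique $K\cup\{c\}$ as the $(q-1)$-set $K$ given the \textit{color} $c$. Setting the switches changes which vertices each color must cover. We give every color a random hypergraph of polylogarithmic degree that has a suitable matching however the switches are set. The unused edges of these hypergraphs must then be covered too.

We cannot predict which edges are unused, but we can predict their degree sequence almost exactly, because a switch only passes vertices from one color to another. We may therefore add edges in advance so that the unused hypergraph becomes nearly regular. An edge-coloring theorem splits it into matchings, which receive new colors, and these matchings are completed from a second, smaller family of random hypergraphs. Again the unused edges have a predictable degree sequence, and we repeat. This iteration is in the spirit of iterative absorption~\cite{BKLO,GKLO}, and especially of the edge version in~\cite{KKKMO}.

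After $O(\log n)$ rounds, the uncovered edges lie in a graph of polylogarithmic maximum degree that was fixed in advance. This graph has an omni-absorber with only $n\,\mathrm{polylog}\,n$ cliques, and for these we can afford private large boosters.

\subsection{Outline of Paper}

Section~\ref{s:prelim} contains notation and tools. Section~\ref{s:omni} builds the spread omni-absorber from two lemmas on switches, which are proved in Section~\ref{s:switches}. Section~\ref{s:nibble} treats the nibble, and Section~\ref{s:proof} completes the proof.

\section{Preliminaries}\label{s:prelim}

\subsection{Notation}

From now on $q\ge3$ is fixed, $n$ is sufficiently large, $V\coloneqq V(K_n)$, and
\[
k\coloneqq q-1,\qquad \ell\coloneqq\lceil\log_2n\rceil,\qquad s\coloneqq\ell^{60k^2},\qquad u\coloneqq s/\ell^{30k},\qquad N\coloneqq k\lfloor n/\ell^3\rfloor .
\]
We write $f=\tO(g)$, or $g=\tOm(f)$, if $f\le g\ell^{O(1)}$. Implicit constants depend only on $q$ and on the implicit constants in the hypotheses at hand. Note that $n^{1-k}=n^{2-q}$. When a statement provides a random object, those of its properties that do not involve probability hold for every outcome.

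A \textit{vector} on a set $S$ is a formal integer combination of symbols $[x,y]=[y,x]$ with $x,y\in S$. Degrees and the number of edges extend linearly to vectors, where the \textit{loop} $[x,x]$ is one edge contributing $2$ to the degree of $x$. Divisibility thus makes sense for vectors, and we write $G\equiv G'$ if $G-G'$ is divisible. Graphs are simple and are identified with the corresponding vectors, so a way of writing a graph as a sum of cliques is a decomposition. We name cliques by their vertex sets. For disjoint sets $C,W$ we write $[C,W]$ for the complete bipartite graph between them, and we put $[v,W]\coloneqq[\{v\},W]$.

A \textit{$k$-graph} is a $k$-uniform hypergraph. For a $k$-graph $\Gamma$, let $\partial\Gamma$ be the sum of the complete graphs on its edges. We call $\Gamma$ \textit{linear} if no two edges share two vertices, that is, if $\partial\Gamma$ is a graph.

\subsection{Spreadness}

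Random $k$-graphs $(\Gamma_j)_j$ are \textit{jointly $\sigma$-spread} if $\Prob{\cS_j\subseteq\Gamma_j\text{ for all }j}\le\sigma^{\sum_j|\cS_j|}$ for all $(\cS_j)_j$. We use the following facts freely.
\begin{itemize}
\item If $\cF_1$ is $\sigma_1$-spread and $\cF_2$ is $\sigma_2$-spread conditionally on $\cF_1$, then $\cF_1\cup\cF_2$ is $(\sigma_1+\sigma_2)$-spread. (Sum over the ways of splitting $\cS$.)
\item If $k$-graphs are generated in phases, and each phase is jointly $\sigma$-spread conditionally on the past, then all of them together are jointly $\sigma$-spread.
\item Conditioning on an event of probability at least $1/2$ at most doubles $\sigma$.
\item A uniformly random perfect matching of the complete $k$-partite $k$-graph with parts of size $h$ is $(e/h)^{k-1}$-spread, since $h!/(h-j)!\ge(h/e)^j$.
\end{itemize}

The next lemma is the minimal fragment argument of Park and Pham~\cite{PP}, stopped early. We give the proof because we need the exponentially small failure probability.

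\begin{lem}\label{lem:fragment}
Let $b,r,t$ be positive integers, and let $\mu$ be the law of a $\sigma$-spread random subset of a finite set $\Omega$ that always has fewer than $2^r$ elements. Let $W$ contain each element of $\Omega$ independently with probability $p\ge16\sigma rt$. With probability at least $1-2^{-bt}$, some $S$ in the support of $\mu$ satisfies $|S\setminus W|<b$.
\end{lem}
\begin{proof}
By taking $t$ independent samples, we may assume that $t=1$. We may also replace $W$ by $W_1\cup\dots\cup W_r$, where the $W_i$ are independent random sets of density $16\sigma$. Put $b_i\coloneqq2^{r-i}b$.

Initially each $S$ in the support is \textit{alive}, and $S_0\coloneqq S$. In round $i$, let $\cA$ be the family of sets $S_{i-1}$ with $S$ alive. For each alive $S$, let $S_i$ be a smallest set of the form $S'\setminus W_i$ with $S'\in\cA$ and $S'\subseteq S_{i-1}\cup W_i$. If $|S_i|\ge b_i$, then $S$ \textit{dies}. By induction, $S_i\subseteq S$ and $S_i\cup W_1\cup\dots\cup W_i$ contains a member of the support. So it suffices that some $S$ survives all $r$ rounds.

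Condition on the rounds before round $i$. Let $\cT(Y)$ be the family of the sets $S_i$ of those $S$ that die when $W_i=Y$. The measure of the dying sets is at most $\sum_{T\in\cT(Y)}\sigma^{|T|}$. Each $T\in\cT(Y)$ is disjoint from $Y$, so $\Prob{W_i=Y}\le(16\sigma)^{-|T|}\Prob{W_i=Y\cup T}$. Hence the expected measure of the dying sets is at most
\[
16^{-b_i}\sum_Z\Prob{W_i=Z}\cdot|\{T\subseteq Z:T\in\cT(Z\setminus T)\}|.
\]
If $Z$ contributes to this sum, then it contains some $S''\in\cA$, which we fix. For each $T$ counted we have $S''\setminus(Z\setminus T)\subseteq T$, and minimality forces equality. So $T\subseteq S''$, which leaves at most $2^{b_{i-1}}=4^{b_i}$ choices for $T$. The expected measure of the sets that ever die is therefore at most $\sum_i4^{-b_i}\le2^{-b}$, and Markov's inequality finishes the proof.
\end{proof}

\subsection{Absorbers, Matchings, and Colorings}

We use five results as black boxes.

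\begin{thm}[Existence of absorbers~\cite{BKLO,GKLO}]\label{thm:absorber}
For every divisible graph $L$ there is a graph $A$, called an absorber for $L$, such that $V(L)\subseteq V(A)$ is independent in $A$ and both $A$ and $A\cup L$ have decompositions.
\end{thm}

\begin{thm}[Haxell~\cite{Ha}]\label{thm:haxell}
Let $\Gamma$ be a $k$-graph on a disjoint union $Z\cup R$ in which each edge has exactly one vertex in $Z$. Suppose that for all nonempty $Z'\subseteq Z$ and all $R'\subseteq R$ with $|R'|\le(2k-3)(|Z'|-1)$, some edge meets $Z'$ and avoids $R'$. Then some matching of $\Gamma$ covers $Z$.
\end{thm}

\begin{thm}[Molloy and Reed~\cite{MR}]\label{thm:MR}
The edges of a linear $k$-graph of maximum degree at most $\Delta$ can be partitioned into $\Delta+O(\Delta^{1-1/k}\log^4\Delta)$ matchings.
\end{thm}

The last two are special cases of statements recorded in~\cite[Section~3]{DKP}.

\begin{lem}[Regularity boosting~\cite{GKLO}]\label{lem:boost}
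There is $\eps=\eps(q)>0$ such that every $n$-vertex graph $J$ with $\delta(J)\ge(1-\eps)n$ has a family of cliques covering each edge $(1/2\pm n^{-1/3})\binom{n-2}{q-2}$ times.
\end{lem}

\begin{thm}[Nibble with reserves~\cite{DP22}]\label{thm:nibble}
For every $r\ge2$ there is $\alpha\in(0,1/2]$ such that the following holds for large $D$. Let $G_1\cup G_2$ be an $r$-uniform hypergraph on a disjoint union $V_1\cup V_2$, with codegrees at most $D^{3/4}$. Suppose that the edges of $G_1$ lie in $V_1$ and that each edge of $G_2$ has exactly one vertex in $V_1$. If $D-D^{3/4}\le d_{G_1}(v)\le D$ and $d_{G_2}(v)\ge D^{1-\alpha}$ for all $v\in V_1$, and $d_{G_2}(v)\le D$ for all $v\in V_2$, then some matching of $G_1\cup G_2$ covers $V_1$.
\end{thm}

\subsection{Random Embeddings}

A \textit{gadget} is a graph with two kinds of vertices. Its \textit{roots} belong to $V$ and form an independent set. Its \textit{free} vertices lie outside $V$ and belong to no other gadget.

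\begin{lem}\label{lem:embed}
Let $T\subseteq V$ and let $U$ be a graph on $V$. Let $(H_j)_j$ be gadgets with $F$ free vertices in total, each of degree at most $D$, and let $Y$ be a set of free vertices. Suppose that each vertex of $V$ has total degree at most $\Lambda$ as a root, and put $\Lambda'\coloneqq\Lambda+D\ell(1+F/|T|)$. Assume that
\begin{itemize}
\item each $H_j$ has at most $|T|/4$ vertices that are free or lie in $T$, and
\item each root and each vertex of $T$ has at most $|T|/(4D)-\Lambda'$ neighbors in $T$ in the graph $U$.
\end{itemize}
Then there is a random map $\phi$, fixing the roots and sending the free vertices to $T$, such that:
\begin{enumerate}[(a)]
\item $\phi$ is injective on each $H_j$, and the graphs $\phi(H_j)$ are edge-disjoint from each other and from $U$;
\item each vertex has at most $\ell(1+F/|T|)$ free preimages and at most $\ell(1+|Y|/|T|)$ preimages in $Y$, so in particular $\Delta(\sum_j\phi(H_j))\le\Lambda'$;
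\item any $t$ distinct free vertices have $t$ prescribed images with probability at most $(4/|T|)^t$.
\end{enumerate}
\end{lem}
\begin{proof}
Place the free vertices one at a time, each uniformly among the vertices of $T$ that preserve (a), and stop if (b) is violated. Before stopping, injectivity excludes at most $|T|/4$ vertices, and each neighbor that is a root or is already placed excludes at most $|T|/(4D)$. So there are at least $|T|/2$ choices, and $t$ prescribed placements occur with probability at most $(2/|T|)^t$.

For a set $Y'$ of free vertices and an integer $t\ge\ell(1+|Y'|/|T|)$, a given vertex thus receives $t$ members of $Y'$ with probability at most $\binom{|Y'|}t(2/|T|)^t\le(2e/\ell)^\ell=o(1/n)$. Hence the process stops with probability $o(1)$. We condition on its not stopping.
\end{proof}

We often choose the gadgets at random before embedding them. Their spread survives the embedding.

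\begin{lem}\label{lem:inherit}
Fix $T$, $U$, and the roots and free vertices of each $H_j$. Let $\Gamma_j$ be independent $\sigma$-spread random $k$-graphs on the sets $V(H_j)$. Let the edges of the $H_j$ and the set $Y$ be chosen along with them, so that the hypotheses of Lemma~\ref{lem:embed} always hold, and then choose $\phi$ by that lemma. Then $(\phi(\Gamma_j))_j$ is jointly $\sigma$-spread.
\end{lem}
\begin{proof}
Given $(\cS_j)_j$, let $t_j$ be the number of vertices of $\bigcup\cS_j$ that are not roots of $H_j$, and let $t\coloneqq\sum_j t_j$. There are at most $(|T|/4)^t$ ways to choose distinct free preimages for these vertices in the respective gadgets. For each choice, the preimages of the edges are present with probability at most $\sigma^{\sum_j|\cS_j|}$. Given this, $\phi$ agrees with the choice with probability at most $(4/|T|)^t$.
\end{proof}

\section{Spread Omni-Absorber Theorem}\label{s:omni}

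Fix pairwise disjoint sets $C^1,W^1,\dots,C^{q+2},W^{q+2}\subseteq V$ with $|C^b|=N$ and $|W^b|=(\ell+1)N$, and let $B_0\coloneqq\sum_b[C^b,W^b]$. Then $\Delta(B_0)=O(n/\ell^2)$. The following theorem is the core of the paper.

\begin{thm}\label{thm:omni}
Let $X\subseteq K_n-B_0$ satisfy $\Delta(X)\le n/s^4$. There is a random pair $(A,\cF)$ such that:
\begin{enumerate}[(a)]
\item $A\subseteq K_n-X$ is divisible and $\Delta(A)=O(n/\ell)$;
\item $\cF$ is an $\tO(n^{2-q})$-spread family of cliques;
\item for every divisible $L\subseteq X$, conditionally on any value of $A$, the family $\cF$ contains a decomposition of $L\cup A$ with probability $1-o(1)$, uniformly in $L$ and $A$.
\end{enumerate}
\end{thm}

\subsection{Omni-Absorbers for Sparse Graphs}

The refined omni-absorbers of Delcourt and Postle~\cite{DPI} come with the degree bound $O(\max\{\Delta(X),\sqrt n\log n\})$. We need a version that remains efficient when $\Delta(X)$ is polylogarithmic. We first solve the problem over the integers, using the random routing of Valiant and Brebner~\cite{VB}.

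\begin{lem}\label{lem:generate}
Let $X$ be a graph on $V$ with $\Delta(X)\le\Delta$, where $\Delta\ge1$. There is a family $\cS$ of subsets of $V$ of size at most $4$, covering the edges of $X$, with each vertex in $O(\Delta\ell^2)$ members, such that every divisible vector supported on $X$ has the form $\sum_{S\in\cS}D_S$ with $D_S$ a divisible vector on $S$.
\end{lem}
\begin{proof}
View $V$ as a subset of the cube $\Omega\coloneqq\{0,1\}^\ell$. It suffices to find such a family of subsets of $\Omega$. Indeed, some map $\Omega\to V$ fixes $V$ and has fibers of size at most $2$, and it sends divisible vectors to divisible vectors.

For each edge $xy\in X$, choose $z\in\Omega$ uniformly and independently, and define a walk $x=x_0,\dots,x_{2\ell}=y$ as follows. For $0\le i\le\ell$, both $x_i$ and $x_{2\ell-i}$ agree with $z$ in the first $i$ coordinates. In the other coordinates they agree with $x$ and $y$, respectively. Consecutive terms are equal or adjacent in the cube. Let $\cS$ consist of all the sets $\{x,x_i,x_{i+1}\}$ and all two-dimensional faces of the cube.

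For a vertex $v$ and $i\le\ell$, at most $2^i\Delta$ walks can have $x_i=v$, each with probability $2^{-i}$. The same holds for $x_{2\ell-i}$. By the Chernoff bound, we may assume that each vertex is on $O(\Delta\ell)$ walks, and hence in $O(\Delta\ell^2)$ members of $\cS$.

Let $G$ be a divisible vector supported on $X$. We reduce it to zero by subtracting divisible vectors on members of $\cS$. The divisible vectors
\[
[x,x_{i+1}]-[x,x_i]-[x_i,x_{i+1}]+[x_i,x_i]
\]
reduce $G$ to a combination of loops and edges of the cube. Suppose that these lie in the subcube spanned by the first $j\ge1$ coordinates. For a vertex $v$ of this subcube with $j$th coordinate $1$, let $v'$ be its neighbor in direction $j$. The divisible vectors $[v,w]-[v,v']-[w,w']+[v',w']$ remove all edges between two such vertices. What remains at $v$ is $\alpha[v,v']+\beta[v,v]$, where $q-1$ divides $\alpha+2\beta$. So
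\[
\alpha[v,v']+\beta[v,v]-(\alpha+\beta)[v',v']
\]
is divisible, and we subtract it. This lowers $j$ by one. We end with a divisible vector on a single vertex, which we also subtract.
\end{proof}

To turn this into an omni-absorber we follow the approach of~\cite{DPI}. The connectors below play the role of the fake edges used there.

\begin{lem}\label{lem:sparse}
Let $L_0\subseteq X\subseteq U$ be graphs on $V$ with $\Delta(U)\le n/\ell$ and $\Delta(X)\le\Delta$, where $1\le\Delta\le n/\ell^{10}$. There are a graph $A\subseteq K_n-U$ and a family $\cH$ of cliques of $X\cup A$ such that each vertex is in $O(\Delta\ell^3)$ members of $\cH$, each edge is in $O(1)$ members of $\cH$, and $\cH$ contains a decomposition of $L\cup A$ for every $L\subseteq X$ with $L\equiv L_0$. In particular, $\Delta(A)=O(\Delta\ell^3)$.
\end{lem}
\begin{proof}
A \textit{connector} on $[x,y]$, where possibly $x=y$, is the gadget obtained from a clique of free vertices by deleting an edge $x'y'$ and adding $xx'$ and $yy'$. It is congruent to $[x,y]$. Put $\lambda\coloneqq q(q-1)$, so that $\lambda[x,y]\equiv0$.

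Take $\cS$ from Lemma~\ref{lem:generate}. For each pair or loop $f$ that lies in a member of $\cS$, list these members as $S_1,\dots,S_t$. For each $i<t$, create $\lambda$ connectors on $f$ that \textit{belong} to both $S_i$ and $S_{i+1}$. If $f\in X$, then the edge $f$ belongs to $S_1$. If $f\in L_0$, create $\lambda-1$ further connectors on $f$ belonging only to $S_1$. Embed the connectors by Lemma~\ref{lem:embed} with $T=V$.

Let $G_S$ be the union of the edges and connectors belonging to $S$. Each $G_S$ has $O(1)$ edges, each edge is in at most two of these graphs, and each vertex is in $O(\Delta\ell^3)$ of them. For each $S$ and each nonempty divisible subgraph of $G_S$, take an absorber from Theorem~\ref{thm:absorber}. These have bounded size, and there are $O(n\Delta\ell^2)$ of them. Embed them by Lemma~\ref{lem:embed}, avoiding $U$ and the connectors. Let $A$ be the union of all connectors and absorbers, and let $\cH$ consist of the cliques in the two decompositions of each absorber. The bounds on $\cH$ follow.

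Now let $L\subseteq X$ with $L\equiv L_0$, and write $L-L_0=\sum_SD_S$. We give each edge of $L$ and each connector to a set to which it belongs. For each $f$, we can split the shared connectors for $i=1,\dots,t-1$ in turn so that the number of items on $f$ given to $S_i$ equals, modulo $\lambda$, the coefficient of $f$ in $D_{S_i}$. The total number of items on $f$ equals, modulo $\lambda$, the coefficient of $f$ in $L-L_0$. So the same then holds for $S_t$. Thus each $S$ receives a subgraph of $G_S$ congruent to $D_S$, which is divisible. Decompose these subgraphs together with their absorbers, and the other absorbers on their own.
\end{proof}

\subsection{Switches}

\begin{definition}
A \textit{switch} is a triple $(v,v',K)$, where $K\subseteq V$ is a $k$-set and $v,v'\in V\setminus K$ are distinct. Its \textit{stars} are $[v,K]$ and $[v',K]$. A \textit{state} $\eps$ of an indexed family $\Sigma$ of switches selects one star of each switch, and $\eps(\Sigma)$ denotes the sum of the selected stars.
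\end{definition}

Switches let us trade a fixed family of cliques for a random one.

\begin{lem}\label{lem:chain}
Let $U$ be a graph on $V$ with $\Delta(U)\le n/\ell$. Let $\cH$ be a family of cliques of $U$, with each edge in $O(1)$ members and each vertex in at most $\Lambda$ members, where $1\le\Lambda\le n/\ell^2$. There is a random triple $(G,\Sigma,\cF)$ such that:
\begin{enumerate}[(a)]
\item $G\subseteq K_n-U$ and $\Delta(G)=O(\Lambda\ell)$;
\item $\Sigma$ is a family of switches, with each vertex in $O(\Lambda\ell)$ switches and each edge in $O(1)$ stars;
\item $\cF$ is an $O(n^{2-q})$-spread family of cliques;
\item for every $\cQ\subseteq\cH$ there is a state $\eps$ such that $G+\sum_{Q\in\cQ}Q-\eps(\Sigma)$ is a sum of members of $\cF$.
\end{enumerate}
\end{lem}
\begin{proof}
For $Q=\{v_1,\dots,v_q\}\in\cH$, take a set $Q^*=\{v'_1,\dots,v'_q\}$ of free vertices. Put
\[
K^j\coloneqq\{v'_1,\dots,v'_{j-1},v_{j+1},\dots,v_q\}\qquad\text{and}\qquad G_Q\coloneqq\sum_{j=1}^q[v'_j,K^j].
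\]
Replacing $v_j$ by $v'_j$ for $j=1,\dots,q$ in turn shows that $Q+G_Q=Q^*+\sum_j[v_j,K^j]$.

Embed the gadgets $G_Q$ by Lemma~\ref{lem:embed} with $T=V$. Let $G$ be their union, let $\Sigma$ consist of all the switches $(v_j,v'_j,K^j)$, and let $\cF$ consist of the cliques $Q^*$. Then (a) and (b) hold, and $\cF$ is $|\cH|\,q!\,(4/n)^q$-spread, which gives (c). For (d), select the stars $[v_j,K^j]$ if $Q\in\cQ$ and the stars $[v'_j,K^j]$ otherwise.
\end{proof}

It remains to absorb $\eps(\Sigma)$. The first of the next two lemmas does this exactly for few switches. The second does it for many switches, up to a sparse remainder. Both are proved in Section~\ref{s:switches}.

\begin{lem}[Private boosters]\label{lem:private}
Let $U$ be a graph on $V$ with $\Delta(U)\le n/\ell$, and let $\Sigma$ be a family of switches with each vertex in $\tO(1)$ of them. There are a random graph $B\subseteq K_n-U$ with $\Delta(B)=O(n/\ell)$ and an $\tO(n^{2-q})$-spread family $\cF$ of cliques such that $B+\eps(\Sigma)$ is a sum of members of $\cF$ for every state $\eps$.
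\end{lem}

\begin{lem}[Shared booster]\label{lem:shared}
Let $C,W\subseteq V$ be disjoint, with $|C|=N$ and $|W|=(\ell+1)N$. Let $U\supseteq[C,W]$ be a graph on $V$ in which each vertex outside $C$ has $O(n/s^3)$ neighbors in $W$. Let $\Sigma$ be a family of switches avoiding $C$, with each vertex in at most $n\ell^5/s^4$ switches and each edge in $O(1)$ stars. There is a random triple $(B,X',\cF)$ such that:
\begin{enumerate}[(a)]
\item $X'\subseteq B$ are graphs with $B\cap U\subseteq[C,W]$, $\Delta(B\setminus[C,W])=O(n/s^3)$, and $\Delta(X')=\tO(1)$;
\item $\cF$ is an $\tO(n^{2-q})$-spread family of cliques;
\item for every state $\eps$, conditionally on any value of $(B,X')$, with probability at least $1-1/n$ there is $L'\subseteq X'$ such that $B+\eps(\Sigma)-L'$ is a sum of members of $\cF$.
\end{enumerate}
\end{lem}

\subsection{Proof of the Spread Omni-Absorber Theorem}

\begin{proof}[Proof of Theorem~\ref{thm:omni}]
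We apply the preceding lemmas in sequence. In each application, $U$ is the union of $B_0$, $X$, and the graphs chosen so far. We will always have $\Delta(U\setminus B_0)=O(n/s^3)$, so the hypotheses on $U$ hold.

Apply Lemma~\ref{lem:sparse} to $X$, with $L_0=\emptyset$ and $\Delta=n/s^4$, to get $(A_1,\cH_1)$. Apply Lemma~\ref{lem:chain} to $\cH_1$ to get $(G_1,\Sigma_1,\cF_1)$. Each vertex is in $O(n\ell^4/s^4)$ switches of $\Sigma_1$. A switch has $q+1$ vertices, so we can partition $\Sigma_1$ into $\Sigma^1,\dots,\Sigma^{q+2}$ with $\Sigma^b$ avoiding $C^b$. For each $b$ in turn, apply Lemma~\ref{lem:shared} to $C^b,W^b,\Sigma^b$ to get $(B^b,X^b,\cF^b)$. The graphs $B^b$ are edge-disjoint. Put $B\coloneqq\sum_bB^b$ and $X'\coloneqq\sum_bX^b$. No later choice depends on any $\cF^b$, so Lemma~\ref{lem:shared}(c) remains valid conditionally on all the graphs and switches that we choose.

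Let $L\subseteq X$ be divisible. Then $L+A_1$ is a sum of distinct members of $\cH_1$. So for some state $\eps$, the vector $L+A_1+G_1-\eps(\Sigma_1)$ is a sum of members of $\cF_1$. Hence, with conditional probability $1-O(1/n)$, there is $L'\subseteq X'$ such that
\begin{equation}\label{eq:first}
L+A_1+G_1+B-L'\ \text{ is a sum of members of }\ \cF_1\cup\bigcup_b\cF^b.
\end{equation}
Every such $L'$ is congruent to $A_1+G_1+B$. Taking $L=\emptyset$ shows that some $L_0\subseteq X'$ is congruent to $A_1+G_1+B$. Choose one as a function of these graphs.

Apply Lemma~\ref{lem:sparse} to $X'$ and $L_0$, with $\Delta=\tO(1)$, to get $(A_2,\cH_2)$. Apply Lemma~\ref{lem:chain} to $\cH_2$ to get $(G_2,\Sigma_2,\cF_2)$, and Lemma~\ref{lem:private} to $\Sigma_2$ to get $(B',\cF')$. For every $L'\subseteq X'$ with $L'\equiv L_0$,
\begin{equation}\label{eq:second}
L'+A_2+G_2+B'\ \text{ is a sum of members of }\ \cF_2\cup\cF'.
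\end{equation}

Let $A\coloneqq A_1+G_1+B+A_2+G_2+B'$. This is a subgraph of $K_n-X$ with $\Delta(A)=O(n/\ell)$. Let $\cF$ be the union of the $q+5$ families in \eqref{eq:first} and \eqref{eq:second}. Each is $\tO(n^{2-q})$-spread conditionally on the earlier steps, which gives (b). Adding \eqref{eq:first} and \eqref{eq:second} gives (c). Finally, (c) with $L=\emptyset$ shows that $A$ is divisible.
\end{proof}

\section{Construction of Large Boosters}\label{s:switches}

\subsection{Private Boosters}

\begin{proof}[Proof of Lemma~\ref{lem:private}]
Suppose that each vertex is in at most $\Lambda$ switches, where $1\le\Lambda=\tO(1)$, and put $h\coloneqq\lfloor n/(\Lambda\ell^2)\rfloor$. For a switch $(v,v',K)$, arrange $k^2$ disjoint sets of size $h$ as the cells of a $k\times k$ grid. Each cell of the first row contains one vertex of $K$. All other vertices are free, and they form a set $R$.

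For each column, take a uniformly random $k$-partite perfect matching on its cells. Do the same for each row, omitting the vertices of $K$. All these choices are independent. The columns give a perfect matching $\cM$ of $R\cup K$, and the rows give a perfect matching $\cM'$ of $R$. A row and a column share only one cell, so $\Gamma\coloneqq\cM\cup\cM'$ is linear. It is $\sigma$-spread with $\sigma=\tO(n^{1-k})$.

Let $H\coloneqq\partial\Gamma+[\{v,v'\},R]$, a gadget with roots $K\cup\{v,v'\}$. Adding $v$ to the edges of $\cM$ and $v'$ to the edges of $\cM'$ decomposes $H+[v,K]$. Exchanging $v$ and $v'$ decomposes $H+[v',K]$.

Embed these gadgets by Lemma~\ref{lem:embed} with $T=V$ and $D=2k$. Here $F=O(n^2/\ell^2)$ and $\Lambda'=O(n/\ell)$. Let $B$ be their union, and let $\cF$ consist of the cliques of both decompositions for every switch.

If a packing $\cS$ lies in $\cF$, then each $Q\in\cS$ has a vertex $c$ such that $Q\setminus\{c\}$ is an edge of the embedded $k$-graph of a switch containing $c$. The sets $Q\setminus\{c\}$ are distinct, since $\cS$ is a packing. So Lemma~\ref{lem:inherit} gives $\Prob{\cS\subseteq\cF}\le(q\Lambda\sigma)^{|\cS|}$.
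\end{proof}

\subsection{Flexible Hypergraphs}

The shared booster is assembled from several kinds of random $k$-graph. The first matches any small subset of one set into another set.

\begin{lem}\label{lem:concentrator}
Let $P,R$ be disjoint sets of size at most $n$ with $|R|=\tOm(n)$, and let $t$ be an integer with $\ell^2\le t=\tO(1)$. There is an $\tO(n^{1-k})$-spread random linear $k$-graph on $P\cup R$, called a \emph{concentrator} from $P$ to $R$, such that:
\begin{enumerate}[(a)]
\item each edge has exactly one vertex in $P$, the degrees in $P$ equal $t$, and the degrees in $R$ are $O(t+t|P|/|R|)$;
\item if $Z\subseteq P$ with $|Z|\le|R|/\ell$, and at most $t/2$ edges at each vertex of $Z$ are deleted, then some matching of the remaining edges meets $P$ exactly in $Z$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $D\coloneqq\lceil4kt(1+|P|/|R|)\rceil$. Create $t$ edges at each vertex of $P$, one edge at a time. Choose the $k-1$ vertices in $R$ successively, each uniformly among the vertices that are new to the edge, have degree less than $D$, and preserve linearity. The degree condition excludes at most $kt|P|/D\le|R|/4$ vertices, and the other conditions exclude $\tO(1)$. So there are always at least $|R|/2$ choices. The result satisfies (a) and is $t(k-1)!(2/|R|)^{k-1}$-spread.

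Let $Z'\subseteq P$ have size $z$ with $1\le z\le|R|/\ell$, and let $R'\subseteq R$ have size at most $2kz$. Conditionally on the past, each edge meets $R'$ with probability at most $4k^2/\ell$. So at least half of the $tz$ edges at $Z'$ meet $R'$ with probability at most $2^{tz}(4k^2/\ell)^{tz/2}\le2^{-tz}$. There are $2^{O(z\ell)}$ pairs $(Z',R')$ for each $z$, so with probability $1-o(1)$ this happens for none of them. Condition on that event. Then some edge at $Z'$ avoids $R'$ even after the deletions in (b), and Theorem~\ref{thm:haxell} applies.
\end{proof}

The second kind has an essentially perfect matching for every admissible choice of a subset of $P$. It serves the same purpose as the robustly matchable templates of Montgomery~\cite{Mo}, but it must be spread as a whole. We build it in layers, each of which halves the number of vertices still to be covered. Lemma~\ref{lem:fragment} is strong enough for a union bound in every layer.

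\begin{lem}\label{lem:flexible}
Let $M=\tOm(n)$ be an integer with $k\ell M\le n$, and let $P,R$ be disjoint sets with $|P|\le M$ and $|R|=k\ell^2M$. There are an $\tO(n^{1-k})$-spread random linear $k$-graph $\Gamma$ on $P\cup R$ and a random set $Y\subseteq R$ such that:
\begin{enumerate}[(a)]
\item each edge has at most one vertex in $P$, $\Delta(\Gamma)\le\ell^4$, and $|Y|\le\ell^8$;
\item for every $Z\subseteq P$ with $k\mid|Z|$, some matching of $\Gamma$ has vertex set $(Z\cup R)\setminus Y'$ with $Y'\subseteq Y$.
\end{enumerate}
\end{lem}

We call $\Gamma$ an \textit{$M$-flexible} $k$-graph rooted at $P$, and we call the vertices of $Y$ \textit{exceptional}.

\begin{proof}
Put $R_0\coloneqq P$, and split $R$ into sets $R_1,\dots,R_\ell$ of size $m\coloneqq k\ell M$. For $j\in[\ell]$, let $\Gamma_j$ be a concentrator from $R_{j-1}$ to $R_j$ with $t=\ell^2$. Let $\cG_j$ be a binomial random $k$-graph on $R_j$ of density $p\coloneqq\ell^3m^{1-k}$. All of these are independent, so their union is $\tO(n^{1-k})$-spread. We claim that the following holds with probability $1-o(1)$.
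\begin{itemize}
\item[$(*)$] For all $j$ and all $S\subseteq R_j$ with $|S|\le m/2$ and $k\mid|S|$, some matching of $\cG_j[R_j\setminus S]$ misses at most $|S|/(2k)$ vertices of $R_j\setminus S$.
\end{itemize}
Fix $j$ and $S$, and put $b\coloneqq\lfloor|S|/(2k^2)\rfloor+1$. The set $R_j\setminus S$ has an $O(m^{1-k})$-spread random perfect matching, with fewer than $2^\ell$ edges. By Lemma~\ref{lem:fragment} with $r=\ell$ and $t=\Omega(\ell^2)$, except with probability $2^{-\Omega(b\ell^2)}$, some matching of $\cG_j[R_j\setminus S]$ misses at most $k(b-1)\le|S|/(2k)$ vertices. There are at most $n^{|S|}\le2^{2k^2b\ell}$ sets of size $|S|$. Summing over $j$ and $|S|$ proves the claim.

Call an edge of some $\cG_j$ \textit{bad} if it shares at least two vertices with another edge of $\cG_j\cup\Gamma_j$. The expected number of bad edges is at most
\[
\ell\left(m^{2k-2}p^2+O(\ell^2m)\,m^{k-2}p\right)=O(\ell^7).
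\]
Let $Y$ be the union of the bad edges, and let $\Gamma$ be $\bigcup_j(\Gamma_j\cup\cG_j)$ without the bad edges. Then $\Gamma$ is linear. By the Markov and Chernoff bounds, (a) holds with probability $1-o(1)$. We condition on (a) and $(*)$.

For (b), put $Z_0\coloneqq Z$. Suppose that $Z_{j-1}\subseteq R_{j-1}$ has size at most $M$ and divisible by $k$. Take a matching of $\Gamma_j$ meeting $R_{j-1}$ exactly in $Z_{j-1}$. It covers a set $S\subseteq R_j$ of size $(k-1)|Z_{j-1}|$. Take the matching given by $(*)$, and let $Z_j$ be the set of vertices of $R_j\setminus S$ that it misses. Then $k\mid|Z_j|$ and $|Z_j|\le|Z_{j-1}|/2$. Since $M<2^\ell$, we have $Z_\ell=\emptyset$, so these matchings together partition $Z\cup R$. Discarding the bad edges uncovers only vertices of $Y$.
\end{proof}

\subsection{Padding}

The remaining $k$-graphs are sampled directly in $K_n$. The $\cP_j$ below correct a degree sequence, and the $\cD_j$ extend matchings until they are nearly perfect.

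\begin{lem}\label{lem:padding}
Let $P\subseteq V$ with $N\le|P|\le\ell^2N$, and let $U$ be a graph with $\Delta(U[P])\le N/s^2$. Let $g\le N/s^3$ be a positive integer and let $f\colon P\to[sg/3,sg]$. There are jointly $\tO(n^{1-k})$-spread random $k$-graphs $\cP_1,\dots,\cP_g,\cD_1,\dots,\cD_g$ on $P$ such that:
\begin{enumerate}[(a)]
\item $U+\sum_j(\partial\cP_j+\partial\cD_j)$ is a graph;
\item $\sum_jd_{\cP_j}(w)=f(w)\pm ug/4$ for all $w\in P$;
\item for each $j$, we have $\Delta(\cD_j)\le s/\ell^2$, and every $Z\subseteq P$ with $|Z|\ge N/\ell^{21}$ spans more than $3u|P|$ edges of $\cD_j$.
\end{enumerate}
\end{lem}
\begin{proof}
A \textit{trial} draws $k$ independent random vertices of $P$. It is \textit{accepted} if they are distinct and no pair of them lies in $U$ or in a previously accepted trial. Each $\cP_j$ consists of the sets accepted in $\lfloor\sum_wf(w)/(kg)\rfloor$ trials, in which vertices are drawn with probability proportional to $f$. Each $\cD_j$ consists of the sets accepted in $u\ell^{24k}|P|$ trials with uniform draws. Then (a) holds. Each $k$-graph uses $\tO(n)$ trials, and the trials independently draw any given sets with probability at most $k!(3/|P|)^k$ each. This gives the joint spread. It remains to show that (b) and (c) hold with probability $1-o(1)$, since we may then condition on them.

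We have $u^2/s\ge\ell^2$. So by the Chernoff bound, with probability $1-o(1)$, each $w$ is drawn $f(w)\pm ug/8$ times in total for the $\cP_j$, and at most $2ku\ell^{24k}\le s/\ell^2$ times for each $\cD_j$. In particular, no vertex is drawn more than $2sg$ times.

As long as no vertex has been drawn more than $2sg$ times, the forbidden pairs form a graph of maximum degree $O(N/s^2)$. Then, given the past and any one of its draws, a trial is rejected with probability $O(s^{-2})$. During this period, the number of rejected trials for the $\cP_j$ that contain $w$ is dominated by a binomial variable of mean $O(g/s)$. It exceeds $ug/(8k)$ with probability $e^{-\Omega(u)}$. This gives (b).

During the same period, a trial for $\cD_j$ is accepted and lies in a given $Z$ as in (c) with conditional probability at least $\ell^{-23k}-O(s^{-2})\ge\ell^{-23k}/2$. A binomial variable of mean at least $u\ell^k|P|/2$ is at most $3u|P|$ with probability at most $e^{-u|P|}$. A union bound over $j$ and $Z$ gives (c).
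\end{proof}

\subsection{The Shared Booster}

\begin{proof}[Proof of Lemma~\ref{lem:shared}]
Split $W$ into sets $W_0,\dots,W_\ell$ of size $N$, and put $P_i\coloneqq W_0\cup\dots\cup W_i$. Let $g_1$ be the power of two in $[n/s^4,2n/s^4)$, let $g_{i+1}\coloneqq g_i/2$, and let $I\le\ell$ satisfy $s\le g_I<2s$. Since $2sg_1\le N$, we can fix disjoint $s$-sets $C_{i,j}\subseteq C$ for $1\le i<I$ and $j\in[g_i]$. Put
\[
M_0\coloneqq\lceil n\ell^6/s^4\rceil\qquad\text{and}\qquad M\coloneqq k\lceil N/\ell^{20}\rceil.
\]
A \textit{token} is an edge $cw$ whose ends are designated as its \textit{color} $c$ and its \textit{point} $w\in W$. To \textit{color} a $k$-set $K$ with $c$ is to use the clique $K\cup\{c\}$. This covers the pairs in $K$ and the tokens $cw$ with $w\in K$.

We build $B$ in stages $0,\dots,I-1$. Stage $i$ creates some tokens and a $k$-graph $\cR_{i+1}$ on $P_{i+1}$ with
\begin{equation}\label{eq:reserve}
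\Delta(\cR_{i+1})\le sg_{i+1}/2.
\end{equation}
Edges are added to $U$ as soon as they are chosen. Outside $[C,W]$, stage $0$ adds a graph of maximum degree $O(n\ell^{16}/s^4)$, and stage $i\ge1$ adds one of maximum degree $O(sg_i)$. The total is $O(n/s^3)$, so each vertex outside $C$ always has at most $N/s^2$ neighbors in $W$ in the graph $U$. Every use of Lemma~\ref{lem:embed} below has $|T|=N$, $D\le s$, $\Lambda'=O(n/s^3)$, and no root in $C$, and each gadget has $o(N)$ vertices that are free or in $T$. Its hypotheses therefore hold.

\medskip\noindent\textbf{Construction of stage $0$.}
For each switch $(v,v',K)$, form a gadget with roots $K\cup\{v,v'\}$ as follows. For each $w\in K$, take a set $K_w$ of $k-1$ free vertices, and join these to each other and to $w$, $v$, and $v'$. Embed these gadgets into $W_0$. We call $K_w\cup\{w,v\}$ and $K_w\cup\{w,v'\}$ \textit{transfer cliques}. For $y\in K_w$, the edges $vy$ and $v'y$ are tokens with point $y$, and we call them \textit{twins}. Each point is in $O(n\ell^9/s^4)$ pairs of twins.

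For $v\in V\setminus C$, let $T_v$ be the set of points of these tokens that have color $v$. Then $|T_v|\le M_0$. Take independent $M_0$-flexible $k$-graphs $\Gamma_v$ rooted at $T_v$, whose other vertices are free. Embed into $W_1$ the gadgets obtained from $\partial\Gamma_v$ by joining a further root $v$ to all the free vertices. The new edges at $v$ are tokens of color $v$. Here and below, an embedded $k$-graph keeps its name. Put $\cR_1\coloneqq\bigcup_v\Gamma_v$. Each vertex of $W_1$ has $O(n\ell^{12}/s^4)$ free preimages. So $\Delta(\cR_1)=O(n\ell^{16}/s^4)$, which gives \eqref{eq:reserve}.

\medskip\noindent\textbf{Construction of stage $i\ge1$.}
For $w\in P_i$, let $\tau_i(w)$ be the number of tokens with point $w$ created in earlier stages, with each pair of twins counted once. Let $\kappa_i(w)$ be the degree of $w$ in $\cR_1\cup\dots\cup\cR_i\cup\cP_1\cup\dots\cup\cP_{i-1}$, where $\cP_1,\dots,\cP_{i-1}$ come from step (1) of the earlier stages. Let $d_i(w)$ be the number in $[0,sg_i/2]$ closest to $\kappa_i(w)-\tau_i(w)$. This is our prediction for the degree of $w$ in the unused part of $\cR_i$. The stage has three steps.
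\begin{enumerate}[(1)]
\item Apply Lemma~\ref{lem:padding} to $P_i$, $g_i$, and $f\coloneqq(s-2u)g_i-d_i$, to get $\cP_{i,j}$ and $\cD_{i,j}$ for $j\in[g_i]$. Put $\cP_i\coloneqq\bigcup_j\cP_{i,j}$.
\item For $j\in[g_i]$, take independent concentrators $\Gamma_{i,j}$ with $t=6u$ from $P_i$ to sets of $M$ free vertices. Their degrees are $O(u\ell^{21})=o(s)$. Embed the gadgets $\partial\Gamma_{i,j}$ into $W_{i+1}$, and let $R_{i,j}$ be the image of the free vertices of $\Gamma_{i,j}$.
\item For $j\in[g_i]$ and $c\in C_{i,j}$, take independent $M$-flexible $k$-graphs $\Gamma_c$ rooted at $R_{i,j}$. Embed the gadgets $\partial\Gamma_c$ into $W_{i+1}$. The tokens of color $c$ are the edges from $c$ to $P_i\cup V(\Gamma_c)$. They lie in $[C,W]$.
\end{enumerate}
Let $\cR_{i+1}$ be the union of all the $\cD_{i,j}$, $\Gamma_{i,j}$, and $\Gamma_c$ of this stage.

A vertex of $P_i$ has degree at most $g_i(s/\ell^2+6u)$ in $\cR_{i+1}$. Now let $w\in W_{i+1}$. By Lemma~\ref{lem:embed}(b) and since $g_i\ge s$, the vertex $w$ lies in at most $\ell(1+g_iM/N)=O(g_i\ell^{-19})$ sets $R_{i,j}$. Each of these contributes at most $s+s\ell^4$ to its degree. Also, $w$ has at most $\ell(1+sg_ik\ell^2M/N)=O(sg_i\ell^{-17})$ free preimages in step (3), each contributing at most $\ell^4$. So $\Delta(\cR_{i+1})=o(sg_i)$, which gives \eqref{eq:reserve}.

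\medskip\noindent\textbf{The graphs $B$ and $X'$.}
Let $B$ consist of all edges chosen in all stages, including the tokens. A token $cw$ is \textit{exceptional} if $w$ is an exceptional vertex of $\Gamma_c$. Each color has at most $\ell^8$ exceptional tokens. Whenever we embed flexible $k$-graphs, we take $Y$ in Lemma~\ref{lem:embed} to be the set of all their exceptional vertices. This happens at most once for each $W_i$, so each point has at most $\ell(1+n\ell^8/N)\le\ell^{13}$ exceptional tokens. Let $X'$ consist of $\partial\cR_I$ and the exceptional tokens. Since $\Delta(\cR_I)\le s^2$, property (a) holds.

\medskip\noindent\textbf{The family $\cF$.}
For $1\le i<I$ and each $k$-set $K$, choose $\chi_i(K)\in[g_i]$ uniformly. These choices are independent of each other and of the construction above. Let $\cF$ consist of the transfer cliques and the cliques $K\cup\{c\}$ of the following two types.
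\begin{enumerate}[(i)]
\item Either $K\in\Gamma_c$, or $c\in C_{i,j}$ and $K\in\cD_{i,j}\cup\Gamma_{i,j}$.
\item We have $c\in C_{i,j}$, $K\in\cR_i\cup\cP_i$, and $\chi_i(K)=j$.
\end{enumerate}

Each edge is in $O(1)$ stars, so a given clique can arise as a transfer clique in only $O(1)$ ways. Each way prescribes the images of $q-2$ free vertices. Edge-disjoint transfer cliques come from different sets $K_w$. So by Lemma~\ref{lem:embed}(c), the transfer cliques are $\tO(n^{2-q})$-spread.

Now condition on the first embedding of stage $0$. Call the $k$-graphs $\Gamma_c$ (for all colors $c$), $\Gamma_{i,j}$, $\cD_{i,j}$, and $\cP_{i,j}$ the \textit{sources}. By Lemmas~\ref{lem:inherit} and~\ref{lem:padding}, applied step by step, they are jointly $\sigma$-spread with $\sigma=\tO(n^{1-k})$. Each $\cR_i\cup\cP_i$ is the union of a fixed list of at most $s^5g_i$ sources; for $i=1$ this uses $n\le s^4g_1$.

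Let $\cS$ be a packing. To bound the probability that all its members have type (i) or (ii), we sum over the choices, for each $Q\in\cS$, of a vertex $c\in Q$, a type, and a source containing $K=Q\setminus\{c\}$. The sets $K$ are distinct. For type (i) there are at most three possible sources. For type (ii), the vertex $c$ determines $i$ and $j$. There are then at most $s^5g_i$ possible sources, and the independent event $\chi_i(K)=j$ has probability $1/g_i$. The probability is therefore at most $(q(3+s^5)\sigma)^{|\cS|}$. This proves (b).

\medskip\noindent\textbf{The decomposition.}
Fix the whole construction and a state $\eps$, so that only the $\chi_i$ remain random. We process the stages in order, making all choices by a fixed rule and revealing $\chi_i$ only at stage $i$. We maintain the following invariant. After stage $i-1$, the cliques used so far cover $\eps(\Sigma)$ and the edges of stages $0,\dots,i-1$ exactly, except for some exceptional tokens and a graph $\partial\cL_i$ with $\cL_i\subseteq\cR_i$.

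At stage $0$, if $\eps$ selects the star $[v,K]$ of a switch, use the $k$ transfer cliques $K_w\cup\{w,v\}$, and symmetrically for $[v',K]$. These cover the star and all of the switch's gadget except $k(k-1)$ tokens of the other color. Exactly one token of each pair of twins remains. For each $v\in V\setminus C$, the points of the remaining twin tokens of color $v$ form a set $Z\subseteq T_v$ with $k\mid|Z|$. Color with $v$ the matching of $\Gamma_v$ given by Lemma~\ref{lem:flexible}(b). This establishes the invariant, with $\cL_1$ the set of uncolored edges of $\cR_1$.

Consider stage $i\ge1$ and a point $w\in P_i$. So far $\kappa_i(w)-d_{\cL_i}(w)$ edges of sources containing $w$ have been colored, and each has covered one token with point $w$. Of the $\tau_i(w)$ tokens at $w$ that were not covered by transfer cliques, at most $\ell^{13}$ remain. Hence $d_{\cL_i}(w)=\kappa_i(w)-\tau_i(w)\pm\ell^{13}$. Since $0\le d_{\cL_i}(w)\le sg_i/2$ by \eqref{eq:reserve}, it follows that $d_{\cL_i}(w)=d_i(w)\pm\ell^{13}$. By Lemma~\ref{lem:padding}(b),
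\[
d_{\cL_i\cup\cP_i}(w)=(s-2u)g_i\pm ug_i/2\qquad\text{for all }w\in P_i.
\]
Reveal $\chi_i$, and let $\cE_j\coloneqq\{K\in\cL_i\cup\cP_i:\chi_i(K)=j\}$. By the Chernoff bound, except with probability $n^2e^{-\Omega(u^2/s)}\le n^{-2}$, every $w\in P_i$ has degree between $s-3u$ and $s-u$ in every $\cE_j$. Assume this, and treat each $j$ in four steps.

First, $\cE_j$ is linear and $s^{1-1/k}\log^4s=o(u)$. So by Theorem~\ref{thm:MR} we can color all of $\cE_j$ with the $s$ colors of $C_{i,j}$ so that each color class is a matching. Each point of $P_i$ is then missed by at most $3u$ of these colors.

Second, for each $c\in C_{i,j}$ in turn, extend its matching by uncolored edges of $\cD_{i,j}$ for as long as possible. Let $Z_c$ be the set of points of $P_i$ that $c$ still misses. Each added edge covers $k$ of the at most $3u|P_i|$ remaining tokens in $[C_{i,j},P_i]$, so fewer than $3u|P_i|$ edges of $\cD_{i,j}$ are ever colored. Lemma~\ref{lem:padding}(c) gives $|Z_c|<N/\ell^{21}\le M/\ell$. Also $k\mid|Z_c|$, because $k\mid|P_i|$.

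Third, for each $c\in C_{i,j}$ in turn, color with $c$ a matching of uncolored edges of $\Gamma_{i,j}$ that meets $P_i$ exactly in $Z_c$. Lemma~\ref{lem:concentrator}(b) provides one, since at most $3u=t/2$ edges at any point of $P_i$ were colored before.

Fourth, each $c\in C_{i,j}$ now misses exactly $M-(k-1)|Z_c|$ points of $R_{i,j}$, and this number is a multiple of $k$. By Lemma~\ref{lem:flexible}(b), coloring a matching of $\Gamma_c$ with $c$ covers all remaining tokens of color $c$, apart from some exceptional ones.

This restores the invariant, with $\cL_{i+1}$ the set of uncolored edges of $\cR_{i+1}$. With probability at least $1-\ell n^{-2}$ all stages succeed. Every clique used lies in $\cF$, and the uncovered edges form a subgraph $L'$ of $X'$. As $(B,X')$ is determined by the construction, this proves (c).
\end{proof}

\section{Spread Nibble with Reserves}\label{s:nibble}

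As in~\cite{DKP}, we make the nibble spread by running it on a random sample of the cliques. Our reserve has density $1/\mathrm{polylog}\,n$, so a sample of polylogarithmic degree is enough.

\begin{lem}\label{lem:nibble}
There is a graph $X\subseteq K_n-B_0$ with $\Delta(X)\le n/s^4$ and the following property. For every $A\subseteq K_n-X$ with $\Delta(A)=O(n/\ell)$, there is an $\tO(n^{2-q})$-spread random family $\cN$ of cliques of $K_n-A$ which, with probability $1-o(1)$, contains a packing that covers every edge of $J\coloneqq K_n-A-X$.
\end{lem}
\begin{proof}
Put each edge of $K_n-B_0$ into $X$ independently with probability $\rho\coloneqq1/(2s^4)$. By the Chernoff bound, there is an outcome in which $\Delta(X)\le n/s^4$ and any $j\le k$ vertices have at least $\rho^jn/2$ common neighbors in $X$. Fix such an $X$.

Given $A$, let $\cQ_1$ be the family of cliques of $J$ from Lemma~\ref{lem:boost}. Let $\cQ_2$ be the family of cliques with one edge in $J$ and all other edges in $X$. Choosing vertices one at a time shows that each edge of $J$ is in at least $\rho^{\binom q2}n^{q-2}$ members of $\cQ_2$. Each edge of $X$ is in at most $2\Delta(X)n^{q-3}=o(n^{q-2})$ members of $\cQ_2$, and any two edges lie in at most $n^{q-3}$ cliques.

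Take $\alpha$ from Theorem~\ref{thm:nibble} with $r=\binom q2$, and let $D\coloneqq\lceil\rho^{-q^2/\alpha}\rceil$, so that $s\le D=\tO(1)$. Let $\cN$ contain each member of $\cQ_1\cup\cQ_2$ independently with probability $2(D-D^{2/3})/\binom{n-2}{q-2}=\tO(n^{2-q})$.

View $G_1\coloneqq\cN\cap\cQ_1$ and $G_2\coloneqq\cN\cap\cQ_2$ as $\binom q2$-uniform hypergraphs on $E(J)\cup E(X)$. An edge of $J$ has expected degree $D-D^{2/3}+o(1)$ in $G_1$, and at least $\rho^{\binom q2}D\ge2D^{1-\alpha}$ in $G_2$. An edge of $X$ has expected degree $o(D)$, and all expected codegrees are $o(1)$. By the Chernoff bound and a union bound, the hypotheses of Theorem~\ref{thm:nibble} hold with probability $1-o(1)$, with $V_1=E(J)$ and $V_2=E(X)$. The resulting matching is the required packing.
\end{proof}

\section{Proof of Theorems~\ref{thm:spread} and~\ref{thm:main}}\label{s:proof}

\begin{proof}[Proof of Theorem~\ref{thm:spread}]
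Fix $X$ as in Lemma~\ref{lem:nibble}, and sample $(A,\cF)$ by Theorem~\ref{thm:omni}. Given $A$, sample $\cN$ by Lemma~\ref{lem:nibble}, independently of $\cF$. Then $\cF\cup\cN$ is $\tO(n^{2-q})$-spread.

With probability $1-o(1)$, the family $\cN$ contains a decomposition of $K_n-A-L$ for some $L\subseteq X$. Choose one as a function of $A$ and $\cN$. Since $K_n$ and $A$ are divisible, so is $L$. Given $A$, the graph $L$ is independent of $\cF$. So by Theorem~\ref{thm:omni}(c), with probability $1-o(1)$ the family $\cF$ contains a decomposition of $L\cup A$.

Hence $\cF\cup\cN$ contains a decomposition of $K_n$ with probability $1-o(1)$. Condition on this event and choose such a decomposition. The conditioning at most doubles the spread, so the result is $\tO(n^{2-q})$-spread.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Theorem~\ref{thm:spread} gives a $\sigma$-spread random decomposition of $K_n$ with $\sigma=\tO(n^{2-q})$. It has fewer than $2^{2\ell}$ cliques. Apply Lemma~\ref{lem:fragment} with $b=1$, $r=2\ell$, and $t=\ell$. For $p\ge32\ell^2\sigma$, the hypergraph $\cG^{(q)}(n,p)$ contains an $(n,q,2)$-Steiner system with probability at least $1-1/n$.
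\end{proof}

\end{document}
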